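\documentclass[aps,prd,amssymb,eqsecnum]{revtex4}
\usepackage{amsmath}

\begin{document}

\title{Covariant Radiation Data for the Gravitational Field at a Timelike Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}

The boundary data in the known strongly well posed formulations of Einstein's equations depend upon an arbitrary timelike vector field, so that one spacetime has many inequivalent descriptions. Friedrich proposed to fix this field by means of the extrinsic curvature of the boundary. We prove that this can be done whenever the boundary has no null principal direction. Three free functions, the mean curvature and the Weyl component $\Psi_0$ in the resulting frame, then determine a vacuum spacetime locally in time. Two solutions are isometric if and only if their data are diffeomorphic, and the whole curvature is estimated, in the interior and on the boundary, without loss of derivatives. The theorem also covers frames which depend upon the Weyl tensor. For a frame aligned with a principal null direction, the problem is well posed if $|\Psi_1|<|\Psi_3|$, while its frozen coefficient version is ill posed if $|\Psi_1|>|\Psi_3|$.

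\end{abstract}

\maketitle

\section{Introduction}

The Cauchy data for Einstein's equations have two geometric properties. Diffeomorphic data lead to isometric solutions, which is {\it geometric uniqueness}. Isometric solutions induce diffeomorphic data, which we call {\it covariance}. In this work we give data for the initial-boundary value problem (IBVP) which have both properties and for which the problem is strongly well posed. By this we mean that the solution and its boundary values are estimated by the data without loss of derivatives.

Strongly well posed problems were found by Friedrich and Nagy~\cite{fn} and, in harmonic coordinates, by Kreiss, Reula, Sarbach and Winicour~\cite{krsw}. In the simplest case, the Friedrich-Nagy data are the mean curvature $K$ of the boundary and the Weyl component $\Psi_0$. They refer to a timelike field $T^a$ tangent to the boundary, which is gauge. Friedrich~\cite{f09} pointed out that data for two choices of $T^a$ cannot be compared without solving the equations. He suggested taking $T^a$ to be a timelike eigenvector of the extrinsic curvature.

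Kreiss and Winicour~\cite{kw} discussed this suggestion, along with the use of principal null directions, and left open whether either leads to a well posed problem. They prescribed instead a conformal class of rank-2 metrics and one component of the extrinsic curvature. Their conditions are of Dirichlet and Neumann type, and they considered covariance unlikely to hold. An example in Sec.~\ref{sec:data} shows that their data, read as fields on an abstract boundary, do not give geometric uniqueness either.

Later work has followed several lines. Fournodavlos and Smulevici~\cite{fs} obtained geometric uniqueness for totally geodesic and umbilic boundaries, where there are no free functions. An and Anderson obtained it after coupling the metric to an auxiliary gauge field~\cite{aa0}. They also proved well-posedness when the induced metric is prescribed and the Brown-York tensor is Lorentzian~\cite{aa1}. Those data are covariant, but the Hamiltonian constraint forces a loss of derivatives. Their twisted Dirichlet data~\cite{aa2} need no convexity but are not gauge invariant. The conformal 3-metric and mean curvature~\cite{aa3} give an ill posed linearized problem at a round tube in Minkowski space~\cite{lrsw}. For perturbations of flat space, Seifert, Abalos and Lehner~\cite{sal} find that no data containing the conformal 3-metric are strongly well posed. We know of no published free data for a finite boundary which are both covariant and strongly well posed.

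Here we carry out Friedrich's proposal, under a weaker hypothesis than the existence of a simple timelike eigenvalue. We also determine when principal null directions can be used. Both results follow from the {\it Covariant Boundary Data Theorem} of Sec.~\ref{sec:data}.

Two difficulties arise when $T^a$ depends upon the solution. First, the boundary condition involves the boundary values of all five Weyl components and of the connection. The energy flux of~\cite{fn} sees only $\Psi_0$ and $\Psi_4$, because the boundary is characteristic. Second, $K$ is given as a function of coordinates carried by $T^a$, so that its gradient appears to cost a derivative. Both are removed by the reduction in Sec.~\ref{sec:pde}, in which the boundary is free and noncharacteristic. The reduced system is solved in Sec.~\ref{sec:est} and the theorem is proved in Sec.~\ref{sec:wp}.

Several ingredients are borrowed. The pair $(K,\Psi_0)$ and the use of the Codazzi equation as an evolution system come from~\cite{fn}; see also~\cite{f21}. Higher spin fields have been treated as twisted Dirac fields in~\cite{muehl}, and the freedom in their symmetrizer is described in~\cite{geroch}. Our choice of that symmetrizer follows the hierarchy of Sommerfeld conditions in~\cite{krsw}. The selection of a frame by minimizing a norm is the idea of Kempf and Ness~\cite{kn}.

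The signature is $(-+++)$. Spinors follow~\cite{pr} and refer to $-g_{ab}$. All fields are smooth up to the boundary. A field is called {\it flat} at $t=0$ if it vanishes there with all its derivatives.

\section{The initial-boundary data}
\label{sec:data}

Let ${\cal S}_0$ be a compact oriented 3-manifold with boundary ${\cal B}_0$, the edge. The spacetime ${\cal M}$ is bounded by ${\cal S}_0$, with future unit normal $n^a$, and by a timelike boundary ${\cal T}$, with outward unit normal $N^a$. The Cauchy data $h_{ab}$ and $k_{ab}$ satisfy the vacuum constraints. The edge angle is given by $\sinh\Theta_0=N_an^a$. On ${\cal T}$ we set
\begin{equation}
 H_{ab}=g_{ab}-N_aN_b,\qquad K_{ab}=H_a^c\nabla_cN_b,\qquad K=H^{ab}K_{ab}.
\end{equation}
A future unit timelike vector $T^a$ tangent to ${\cal T}$ defines the {\it screen} orthogonal to $T^a$ and $N^a$, with metric $Q_{ab}=H_{ab}+T_aT_b$. It also defines, up to phase, a spin frame with
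\begin{equation}
 \ell^a=o^A\bar o^{A'}=\frac{T^a+N^a}{\sqrt2},\qquad
 \underline\ell^a=\iota^A\bar\iota^{A'}=\frac{T^a-N^a}{\sqrt2},\qquad
 m^a=o^A\bar\iota^{A'} .
\end{equation}
The Weyl components $\Psi_0,\dots,\Psi_4$ refer to this frame.

We first explain why the data of~\cite{kw} must be changed. They are the conformal class $\{Q_{ab}\}$ and the scalar $L=(H^{ab}-T^aT^b)K_{ab}$. For $\lambda>0$ consider the vacuum plane waves
\begin{equation}
 g_\lambda=\lambda^2(-dt^2+dx^2)+a(u)^2dy^2+b(u)^2dz^2,\qquad u=t-x,
\end{equation}
with $a=b=1$ for $u\le0$ and $a''/a=-b''/b=e^{-1/u}$ for $u>0$. Take the region $t\ge0$, $x\ge F(t)$, with $T^a$ orthogonal to the symmetry planes. The condition $L=0$ is a second order ordinary differential equation for $F$ which does not contain $\lambda$. Its solution with $F(0)=F'(0)=0$ is flat at $t=0$.

In the coordinates $(t,\lambda(x-F),y,z)$, all these metrics have the same Minkowskian Cauchy data, the same $\{Q_{ab}\}$, and $L=\Theta_0=0$. But along the geodesics of ${\cal T}$ normal to the edge, the tidal curvature at proper time $\tau$ has magnitude $\lambda^{-2}e^{-\lambda/\tau}(1+o(1))$. No two of them are therefore isometric near ${\cal S}_0$. The uniqueness argument of~\cite{kw} does not apply because the passage to harmonic coordinates moves the points of ${\cal T}$, and so changes the functions which represent the data.

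We tie both the direction and the parametrization of the flow on ${\cal T}$ to the geometry. Consider the Euclidean norm of $K_{ab}$ measured by $T^a$,
\begin{equation}
 |K|_T^2=(H^{ac}+2T^aT^c)(H^{bd}+2T^bT^d)K_{ab}K_{cd}.
 \label{eq:norm}
\end{equation}

\medskip
\noindent{\bf Lemma 1.} {\it If $K_{ab}$ has no null eigenvector tangent to ${\cal T}$, then (\ref{eq:norm}) has exactly one critical point $T^a$, which is a nondegenerate minimum. If in addition $K_{ab}$ has a timelike eigenvector, it is parallel to $T^a$.}

\medskip
\noindent{\it Proof:} A geodesic in the hyperbolic plane of unit vectors has the form $T=(e^\sigma p+e^{-\sigma}q)/\sqrt2$, with $p,q$ null and $p_aq^a=-1$. Let $z$ be a unit tangent vector orthogonal to both. Then
$$
 |K|_T^2=e^{4\sigma}K_{pp}^2+2e^{2\sigma}K_{pz}^2+2K_{pq}^2+K_{zz}^2
 +2e^{-2\sigma}K_{qz}^2+e^{-4\sigma}K_{qq}^2 .
$$
Now $K_{pp}=K_{pz}=0$ only if $p$ is an eigenvector. Hence the second derivative is positive. The function also tends to infinity, uniformly over the circle of rays from a given point. This gives the first statement. The derivative of (\ref{eq:norm}) in the direction $m^a$ is $8G_*$, where
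\begin{equation}
 G_*=K_{ac}K^c{}_bT^am^b+2(K_{ab}T^aT^b)(K_{cd}T^cm^d).
 \label{eq:Gstar}
\end{equation}
This vanishes if $T^a$ is an eigenvector, which proves the lemma.
\medskip

The hypothesis holds if $K_{ab}$ has a timelike eigenvector with simple eigenvalue. Examples are static tubes over surfaces of positive Gauss curvature in Minkowski space, and the Schwarzschild tubes $r={\rm const}>2M$, $r\ne3M$. It also holds whenever the three eigenvalues, real or complex, are distinct. Thus it defines an open dense set of tensors.

More generally, a {\it rule} is a smooth complex function $G$ of the tetrad components of $K_{ab}$ and of the Weyl tensor $C_{abcd}$, with a definite spin weight. We impose $G=0$ as an equation for $T^a$. An infinitesimal change of $T^a$ at fixed $N^a$ is given by
\begin{equation}
 \delta o=\beta\iota,\qquad \delta\iota=\bar\beta o,\qquad\beta\in{\mathbb C}.
 \label{eq:boost}
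\end{equation}
A solution of $G=0$ is {\it regular} if the real linear map $\beta\mapsto\delta G$ is invertible. In that case, vary the Weyl tensor by $\delta\Psi_k$, at fixed $K_{ab}$, and choose $\beta$ to preserve $G=0$. The total change of $\Psi_0$ is
\begin{equation}
 \delta\Psi_0+4\beta\Psi_1=\delta\Psi_0-\sum_{k=0}^4c_k(\delta\Psi_k),
 \label{eq:ck}
\end{equation}
which defines real linear maps $c_k:{\mathbb C}\to{\mathbb C}$. We call the sum of their operator norms,
\begin{equation}
 \rho=\sum_{k=0}^4\|c_k\|,
\end{equation}
the {\it reflection coefficient}. It vanishes for any rule which does not involve the Weyl tensor, such as $G_*$.

Let $T^a$ be a smooth solution of $G=0$ on ${\cal T}$. The boundary data are $K$ and the symmetric trace-free screen tensor
\begin{equation}
 \psi^{ab}=Q^{ac}Q^{bd}C_{cedf}\ell^e\ell^f ,
 \label{eq:psi}
\end{equation}
which is equivalent to $\Psi_0$. In vacuum, the Gauss-Codazzi equations express $C_{abcd}$ on ${\cal T}$ in terms of $H_{ab}$, $K_{ab}$ and their tangential derivatives. So $T^a$, $K$ and $\psi^{ab}$ are local invariants of the boundary.

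To write the data as functions, label each streamline of $T^a$ by its initial point $y\in{\cal B}_0$ and let $\tau$ be its proper time. Carry the screen back to $\tau=0$ by Fermi transport, i.e. by $Q^a_bT^c\nabla_cv^b=0$. We obtain a scalar $K(\tau,y)$ and a trace-free tensor $\psi^{ab}(\tau,y)$ on the screen at the edge. These are three real functions. A different choice of ${\cal S}_0$ only moves the base point on each streamline.

At the edge, $C_{abcd}$ is fixed by the Cauchy data. The components of $K_{ab}$ with an index tangent to ${\cal B}_0$ are fixed by the Cauchy data and $\Theta_0$, and the remaining component by $K(0,y)$. Let $T_0^a$ be the value of $T^a$ at the edge. We make two definitions.

The data are {\it admissible} if $T_0^a$ is a regular solution of $G=0$ with $\rho<1$ at every point of ${\cal B}_0$.

The data are {\it compatible} if they are induced by a formal solution. This means a smooth metric $g^0$ on ${\cal M}$, whose Ricci tensor is flat on ${\cal S}_0$, which induces $(h_{ab},k_{ab},\Theta_0,T_0^a)$, and which induces $(K,\psi^{ab})$ up to terms flat at $\tau=0$.

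\medskip
\noindent{\bf Covariant Boundary Data Theorem:} {\it Fix a rule $G$, and let $(h_{ab},k_{ab},\Theta_0,T_0^a,K,\psi^{ab})$ be admissible and compatible data.

(i) The data are induced, locally in time, by a smooth vacuum spacetime.

(ii) Two such spacetimes are isometric near ${\cal S}_0$, by a map respecting ${\cal S}_0$, ${\cal T}$, $T_0^a$ and the orientation, if and only if their data agree for small $\tau$ up to an orientation preserving diffeomorphism of ${\cal S}_0$.

(iii) The time of existence is locally uniform and the solution depends continuously on the data in $C^\infty$. Let $U$ denote the components of the frame, connection and Weyl tensor in the gauge of Sec.~\ref{sec:pde}. For every integer $s\ge0$, the difference of two nearby solutions satisfies
\begin{equation}
 \|\delta U\|_{H^s({\cal M})}+\|\delta U\|_{H^s({\cal T})}+\|\delta K_{ab}\|_{H^s({\cal T})}
 \le C\left(\|\delta\psi\|_{H^s}+\|\partial_\tau\delta K\|_{H^s}+I_s\right).
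 \label{eq:main}
\end{equation}
Here $I_s$ is the sum of the $L_2$ norms, on ${\cal S}_0$ and ${\cal B}_0$, of the initial differences of the unknowns and their derivatives up to order $s$. The constant depends upon bounds for finitely many derivatives of the two solutions and their data.

(iv) Compatibility restricts only the Taylor series of $\psi^{ab}$ at $\tau=0$. Any admissible $(h_{ab},k_{ab},\Theta_0,T_0^a,K)$ has a compatible $\psi^{ab}$, to which any flat term may be added.

For the rule $G_*$, the data are admissible whenever $K_{ab}$ has no null eigenvector at the edge, and $T_0^a$ is then determined by the other data.}
\medskip

The last sentence follows from Lemma 1. The remainder is proved in the next three sections.

\section{Reduction to PDEs}
\label{sec:pde}

Since ${\cal S}_0$ is parallelizable, we can choose along it an oriented orthonormal spacetime frame $e_a$. We tilt the future timelike vector $e_0$ so that it points out through the boundary,
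\begin{equation}
 g(e_0,N)>0\quad\hbox{on }{\cal B}_0 .
 \label{eq:out}
\end{equation}
Propagate the frame parallelly along the geodesics tangent to $e_0$. Use their proper time $t$ and their initial points as coordinates, so that $e_0=\partial_t$. In a collar of the edge write the initial point as $(X,y)$, with $X\ge0$ and $y\in{\cal B}_0$. For small $t$, the spacetime is then the region
\begin{equation}
 X\ge F(t,y),\qquad F(0,y)=0,\qquad\partial_tF>0 .
\end{equation}
The geodesics leave through ${\cal T}$ and none enter. Hence this gauge is determined by the metric in ${\cal M}$ and needs no boundary data. From now on $a,b,\dots$ are frame indices, $\theta^a$ is the coframe and $y^i=(t,y)$.

Let $\omega_a=(\omega_a{}^c{}_b)$ be the connection matrices, with $\nabla_ae_b=\omega_a{}^c{}_be_c$ and $\omega_0=0$. The structure equations and Bianchi identities give
\begin{equation}
 \partial_te_a=-\omega_a{}^c{}_0\,e_c,\qquad
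 \partial_t\omega_a=-\omega_a{}^c{}_0\,\omega_c+W(e_0,e_a),
 \label{eq:frame}
\end{equation}
\begin{equation}
 \nabla^{AA'}\Psi_{ABCD}=0 .
 \label{eq:weyl}
\end{equation}
We take the unknown $\Psi_{ABCD}$ to be symmetric {\it only in its last three indices}. It consists of a totally symmetric part $\Phi_{ABCD}$ and a trace $\varphi_{CD}=\Psi^A{}_{ACD}$. The tensor $W$ is the Weyl tensor built from $\Phi_{ABCD}$, and $W(e_0,e_a)$ is its curvature operator. Thus (\ref{eq:weyl}) is a determined system, whose principal part is four copies of the Weyl neutrino operator. We put $U=(e_a,\omega_a,\Psi)$.

Next we derive evolution equations on the boundary. Let $D_a=H_a^b\nabla_b$. On frame components, regarded as functions of $y^i$, it acts as $H_a^b(e_b^i\partial_i+\omega_b)$. Write $\kappa$ for the mean curvature as an unknown, and set
\begin{equation}
 \pi_{cab}=D_cK_{ab}-Q_{ab}D_c\kappa .
\end{equation}
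For any timelike hypersurface in any spacetime, the Codazzi equation and $N^aD_cK_{ab}=-K_c{}^aK_{ab}$ give
\begin{align*}
 T^c(D_cK_{ab}-D_aK_{cb})&=T^cH_a^fR_{cfbd}N^d-N_aT^cK_c{}^dK_{db}=:Z_{ab},\\
 D^cK_{cb}-D_b\kappa&=H_b^cR_{cd}N^d-N_bK^{cd}K_{cd}=:Z_b .
\end{align*}
Since $D_b\kappa-Q_b^cD_c\kappa=-T_bT^cD_c\kappa$, it follows that
\begin{equation}
 T^c\pi_{cab}-T^c\pi_{acb}-T_a\pi^c{}_{cb}=-H_{ab}T^cD_c\kappa+Z_{ab}-T_aZ_b .
 \label{eq:cod}
\end{equation}
This holds for any unit timelike tangent field $T^a$. The only derivative of $\kappa$ on the right is along $T^a$, and this derivative is given by the data. We adjoin the equations
\begin{equation}
 T^cD_cN_b=T^cK_{cb},
 \label{eq:N}
\end{equation}
\begin{equation}
 T^cD_c\tau=1,\qquad T^cD_cY=0,\qquad T^cD_c\kappa=(\partial_\tau K)(\tau,Y),
 \label{eq:lab}
\end{equation}
\begin{equation}
 T^cD_c\Lambda=[T^cD_cQ,Q]\,\Lambda .
 \label{eq:fermi}
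\end{equation}
Initially $\tau=0$, $Y=y$, $\kappa=K(0,y)$ and $\Lambda=1$. Here $Y$ is the streamline label, $Q$ is the projection onto the screen, and the columns of the matrix $\Lambda$ are differentiated as vectors. The commutator in (\ref{eq:fermi}) is skew, and $Q(DQ)Q=0$. It follows that $\Lambda$ maps the screen at the edge onto the current screen by Fermi transport.

The boundary unknowns are $V=(\tau,Y,\kappa,N_a,K_{ab},\Lambda)$. We impose no algebraic constraints on them. To this end we embed ${\cal B}_0$ in a Euclidean space and extend the data smoothly in $(\tau,Y)$. In all coefficients, $N_a$ is replaced by its normalization. In $G$, we use $W$ and the symmetric tangential part of $K_{ab}$. By regularity and the implicit function theorem, $G=0$ then defines
\begin{equation}
 T^a=T^a(y,N_b,K_{bc},W)
 \label{eq:T}
\end{equation}
near the edge values. On the right side of (\ref{eq:cod}) we replace the Riemann tensor by $W$ and use (\ref{eq:lab}).

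It remains to determine $F$. If $N_a$ is normal to the graph $X=F$ then $\partial_iF=p_i$, where
\begin{equation}
 p_i(U,V)=-\frac{N_a\theta^a(\partial_i)}{N_a\theta^a(\partial_X)} .
\end{equation}
Fix a metric on ${\cal B}_0$ and let $P=(-{\rm div\,grad})^{1/2}$. We impose the following consequence of $\partial_iF=p_i$:
\begin{equation}
 (\partial_t+P)F=p_t-P^{-1}{\rm div}\,p,\qquad F|_{t=0}=0 .
 \label{eq:F}
\end{equation}
The divergence acts on the part of $p$ tangent to ${\cal B}_0$, and $P^{-1}{\rm div}$ is bounded on each Sobolev space. This equation makes $F$ one derivative smoother than $p$, even when $p$ is not a gradient.

Let $\Pi$ be the projection onto symmetric trace-free tensors on the screen at the edge point $y$, and let $\psi[W]$ be the right side of (\ref{eq:psi}) formed with $W$. The boundary conditions are
\begin{equation}
 b(U,V):=\Big(\varphi_{CD},\ \Pi\big(\psi[W]-\Lambda\,\psi(\tau,Y)\Lambda^{\rm T}\big)\Big)=0 .
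 \label{eq:bc}
\end{equation}

Finally, we fix the domain by the substitution $X=x+\chi(x)F(t,y)$, where $\chi$ is a cutoff in the collar with $\chi=1$ near $x=0$. On $[0,t_1]\times{\cal S}_0$, equations (\ref{eq:frame}) and (\ref{eq:weyl}) become
\begin{equation}
 A^\mu(U,F,\partial F)\,\partial_\mu U=f(U).
 \label{eq:U}
\end{equation}
On $[0,t_1]\times{\cal B}_0$, equations (\ref{eq:cod})--(\ref{eq:fermi}) have the form
\begin{equation}
 S^i\,(R\,\partial_iV-J\,\partial_iU)=f' ,
 \label{eq:V}
\end{equation}
where $S^i,R,J,f'$ are smooth functions of $(U,V)$. Dependence on position is suppressed. The matrix $R$ is triangular with unit diagonal. Its off-diagonal entries come from $D_c\kappa$ in $\pi_{cab}$ and from $D_cQ$ in (\ref{eq:fermi}). The matrix $J$ occurs only in (\ref{eq:fermi}), through the dependence of $Q$ upon $W$.

The matrices $S^i$ are symmetric and $S^t>0$. This is clear for the transport equations. For (\ref{eq:cod}), with $a$ raised and $b$ fixed, the symbol in a tangential direction $\xi$ is the bilinear form
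$$
 (T\cdot\xi)(u\cdot v)-(T\cdot u)(\xi\cdot v)-(T\cdot v)(\xi\cdot u).
$$
When $\xi$ is the tangential part of $dt$, it is timelike with $T\cdot\xi>0$. The form is then positive definite, being twice the energy form of a scalar field with gradient $u$.

We call (\ref{eq:F})--(\ref{eq:V}) the {\it reduced system}. Any vacuum spacetime with the given data solves it for small $t$. The formal solution $g^0$ solves it up to residuals which are flat at $t=0$.

\section{Energy estimates for the reduced system}
\label{sec:est}

\subsection{The boundary flux}

Let a star denote the value at $t=0$. We replace $V$ by $V-R_*^{-1}J_*U$ and keep the same name. This preserves the form of (\ref{eq:V}) and arranges that $J_*=0$. Define $B=(\partial b/\partial U)_*$, at fixed new $V$.

A variation of $U$ now changes $\Lambda$ by $[\delta Q,Q]$. This does not contribute to $B$, since $Q[\delta Q,Q]Q=0$. Also, (\ref{eq:boost}) changes $m^a$ by a multiple of $T^a$, which is annihilated by $\psi[W]$. Therefore $\Pi\,\delta\psi[W]$ corresponds to (\ref{eq:ck}), and $B\,\delta U=0$ means
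\begin{equation}
 \delta\varphi=0,\qquad\delta\Psi_0=\sum_{k=0}^4c_k(\delta\Psi_k).
 \label{eq:ker}
\end{equation}

\medskip
\noindent{\bf Lemma 2.} {\it If $\rho<1$, then (\ref{eq:U}) can be written as a symmetric hyperbolic system with noncharacteristic boundary, whose outward flux at $t=0$ satisfies
\begin{equation}
 {\cal F}(\delta U)\ge c\,|\delta U|^2-C\,|B\,\delta U|^2,\qquad c>0 .
 \label{eq:diss}
\end{equation}
The rank of $B$ equals the number of incoming characteristics.}

\medskip
\noindent{\it Proof:} By (\ref{eq:out}), the variables $e_a$ and $\omega_a$ are strictly outgoing and their flux is positive definite.

Let $u_k$ and $v_k$, $k=0,\dots,3$, be the components of $o^A\delta\Psi_{ABCD}$ and $\iota^A\delta\Psi_{ABCD}$ with $k$ of the remaining indices contracted with $\iota$ and the others with $o$. The principal part of (\ref{eq:weyl}) consists of the pairs
\begin{equation}
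 \underline\ell^a\partial_au_k-m^a\partial_av_k,\qquad
 \ell^a\partial_av_k-\bar m^a\partial_au_k .
 \label{eq:pairs}
\end{equation}
It is symmetric hyperbolic for any positive Hermitian form on the indices $BCD$. At the edge take the diagonal form with weights $w_k>0$. This does not depend on the phase of $o$, so it is defined on all of ${\cal B}_0$. Extend it to a positive form on ${\cal S}_0$, independent of $t$. Up to a positive factor, the outward flux is the nondegenerate form
$$
 {\cal F}_\Psi=\sum_{k=0}^3w_k\left(|v_k|^2-|u_k|^2\right).
$$
It has eight real negative directions, and (\ref{eq:ker}) consists of eight independent real conditions.

If $\delta\varphi=0$ then $u_k=\delta\Psi_k$ and $v_k=\delta\Psi_{k+1}$. Since $\rho<1$, there are smooth functions $r_k>\|c_k\|/(1-\|c_0\|)$, $k=1,\dots,4$, with $r=\sum r_k<1$. Choose $w_k=r_{k+1}+\dots+r_4$. By (\ref{eq:ker}) and the Cauchy-Schwarz inequality, $|\delta\Psi_0|^2\le r\sum_1^4r_k|\delta\Psi_k|^2$. Thus on the kernel of $B$
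\begin{equation}
 {\cal F}_\Psi=-r|\delta\Psi_0|^2+\sum_{k=1}^4r_k|\delta\Psi_k|^2
 \ge(1-r^2)\sum_{k=1}^4r_k|\delta\Psi_k|^2 .
\end{equation}
So the total flux is positive definite on that kernel. By compactness this gives (\ref{eq:diss}) and proves the lemma.

\subsection{The quasilinear problem}
\label{sec:iter}

We use the following linear result~\cite{rm}. A symmetric hyperbolic system with smooth coefficients, noncharacteristic boundary and smooth maximally dissipative boundary conditions has a unique smooth flat solution whenever the forcing and boundary data are smooth and flat at $t=0$.

\medskip
\noindent{\bf Lemma 3.} {\it For some $t_1>0$, the reduced system has a smooth solution with the same Taylor series at $t=0$ as the formal solution.}

\medskip
\noindent{\it Proof:} Write ${\bf u}=(U,V,F,\partial F)$. Let $U^0,V^0$ be smooth fields with the required Taylor series. Define iterates by the linear problems
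\begin{align}
 &A^\mu({\bf u}^j)\partial_\mu U^{j+1}=f({\bf u}^j),\qquad
 BU^{j+1}=BU^j-b({\bf u}^j)\ \hbox{ on }{\cal T},\label{eq:itU}\\
 &S^i({\bf u}^j)\left(R({\bf u}^j)\partial_iV^{j+1}-J({\bf u}^j)\partial_iU^j\right)=f'({\bf u}^j).
 \label{eq:itV}
\end{align}
For each $j\ge0$, $F^j$ solves (\ref{eq:F}) with $p=p(U^j,V^j)$.

Suppose that ${\bf u}^j$ is pointwise within $\epsilon$ of ${\bf u}_*$. For small $\epsilon$, the conclusions of Lemma 2 persist for the coefficients $A^\mu({\bf u}^j)$. The next iterate then exists, is smooth, and $\hat{\bf u}^{j+1}={\bf u}^{j+1}-{\bf u}^0$ is flat. Moreover, $J$ and $B-\partial b/\partial U$ are $O(\epsilon)$.

{\it Basic inequalities.} Choose finitely many $t$-independent vector fields $Z$ tangent to ${\cal T}$, including $\partial_t$. They are to span the tangent spaces of $x={\rm const}$ in a thin collar, where $A^x$ is invertible, and all directions elsewhere. Let $\|\cdot\|_s$ be the interior $H^s$ norm with each derivative weighted by $e^{-\gamma t}$, and put
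$$
 |u|_s^2=\sum_{|\alpha|\le s}\int_{\cal T}e^{-2\gamma t}|Z^\alpha u|^2 .
$$
For flat fields, integration by parts and (\ref{eq:diss}) give
\begin{align}
 \gamma\|u\|_0^2+|u|_0^2&\le C_0\left(|Bu|_0^2+\gamma^{-1}\|A^\mu\partial_\mu u\|_0^2\right),\label{eq:e1}\\
 \gamma|v|_0&\le C_0|S^i\partial_iv|_0,\label{eq:e2}\\
 |\partial_tF|_0^2+|PF|_0^2&\le|(\partial_t+P)F|_0^2,\label{eq:e3}\\
 \gamma|u|_{s-1}\le|u|_s,&\qquad\gamma\|u\|_{s-1}\le\|u\|_s .\label{eq:e4}
\end{align}
The first two require $\gamma$ to exceed a number which depends upon the $C^1$ norm of ${\bf u}^j$. Here and below $C_0\ge1$ depends only upon the initial values and the data, and not upon $s$, $\gamma$ or $\epsilon$. In (\ref{eq:e3}) we used that the cross term $\int e^{-2\gamma t}\partial_t(F,PF)\,dt$ is nonnegative. Since $\partial_t$ and $P$ commute, (\ref{eq:e3}) also bounds $\hat F^j$ and $\partial\hat F^j$ in $H^s$ by the $H^s$ norm of $p^j-p^0$.

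{\it Higher derivatives.} Define
$$
 E_s^j=\|\hat U^j\|_s+|\hat U^j|_s+8C_0|\hat V^j|_s ,
$$
with $C_0$ as in (\ref{eq:h1}) and (\ref{eq:h2}) below. Let $d_s$ be the weighted $H^s$ norm of the residuals of ${\bf u}^0$. We consider two cases:

(a) $s=9$, $\gamma t_1\le1$ and $E_9^j\le1$;

(b) $s\ge10$, and all iterates are known to be bounded in $H^{s-1}$.

\noindent Apply $Z^\alpha$, $|\alpha|\le s$, to the equations for $\hat U^{j+1}$ and $\hat V^{j+1}$. The terms with $s+1$ derivatives combine into
$$
 A^\mu\partial_\mu Z^\alpha\hat U^{j+1},\qquad
 S^i\partial_i\left(R\,Z^\alpha\hat V^{j+1}-J\,Z^\alpha\hat U^j\right).
$$
Apart from the residuals, each remaining term is a product of derivatives, of order at most $s$ each and at most $s+1$ in total. It contains at least one hatted factor and at most one factor from step $j+1$. At most one factor has order above $(s+1)/2$.

We estimate the highest hatted factor in weighted $L_2$ and the other factors by Sobolev's inequality. The Sobolev constant for flat fields is independent of $t_1$, since they extend by zero to $t<0$. In either case the remaining terms are bounded by $C(E^j_s+E^{j+1}_s+d_s)$. The constant $C$ may depend upon $s$, but not upon $j$ or $\gamma$, nor upon $t_1$ in case (a).

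The differentiated boundary condition is
$$
 BZ^\alpha\hat U^{j+1}=\left(B-\frac{\partial b}{\partial U}\right)Z^\alpha\hat U^j
 -\frac{\partial b}{\partial V}Z^\alpha\hat V^j+\dots,
$$
where the dots are residuals and terms of order at most $s-1$ in the hatted fields. These terms gain a factor $\gamma^{-1}$ by (\ref{eq:e4}). With
$$
 {\cal E}=C\gamma^{-1/2}(E_s^j+E_s^{j+1})+Cd_s,
$$
the inequalities (\ref{eq:e1}) and (\ref{eq:e2}) now give
\begin{align}
 |\hat U^{j+1}|_s&\le C_0\left(\epsilon|\hat U^j|_s+|\hat V^j|_s\right)+{\cal E},\label{eq:h1}\\
 |\hat V^{j+1}|_s&\le C_0\,\epsilon|\hat U^j|_s+{\cal E},\label{eq:h2}
\end{align}
and $\|Z^\alpha\hat U^{j+1}\|_0\le{\cal E}$. The $x$-derivatives in the collar are obtained successively by solving (\ref{eq:itU}) for $\partial_xU^{j+1}$. This uses at most $s-1$ derivatives of the coefficients, so that $\|\hat U^{j+1}\|_s\le{\cal E}$ after enlarging $C$.

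Fix $\epsilon$ with $(C_0+8C_0^2)\epsilon\le1/8$. This choice is independent of $s$. Adding the estimates and taking $\gamma$ large, we obtain
\begin{equation}
 E_s^{j+1}\le\tfrac12E_s^j+Cd_s .
 \label{eq:contr}
\end{equation}

{\it Convergence.} Fix $\gamma$ as required in case (a). Choose $\eta\le1$ so that $E_9^j\le\eta$ implies $|\hat{\bf u}^j|\le\epsilon/2$ pointwise. Then choose $t_1\le1/\gamma$ so that $|{\bf u}^0-{\bf u}_*|\le\epsilon/2$ and $Cd_9\le\eta/2$. By induction on $j$, all iterates exist on $[0,t_1]$ and satisfy $E_9^j\le\eta$. By induction on $s$, case (b) bounds them in every $H^s$ on the same interval, with $\gamma$ depending upon $s$.

Now subtract the equations for consecutive iterates and use the mean value theorem. The same argument with $s=0$ gives (\ref{eq:contr}) for the differences, with no residual. So the iterates converge in $L_2$ and, by interpolation, in every $H^s$. The limit solves the reduced system. This proves the lemma.

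\section{The strong well-posedness of the covariant IBVP}
\label{sec:wp}

\subsection{The Einstein equations}

Take the solution of Lemma 3 and return to the coordinate $X$. Let $g_{ab}$ be the metric for which $e_a$ is orthonormal. For small $\epsilon$, the slices $t={\rm const}$ are spacelike, the boundary $X=F$ is timelike and $\partial_tF>0$. The matrices $\omega_a$ define a metric connection. Its torsion and curvature defect are the 2-forms
$$
 \Sigma^a=d\theta^a+\omega^a{}_b\wedge\theta^b,\qquad
 \Delta=d\omega+\omega\wedge\omega-W .
$$
By compatibility, $\Sigma$, $\Delta$ and $\varphi$ are flat at $t=0$. We show that they vanish. Below, $O(\cdot)$ denotes a linear expression with smooth coefficients and $d_\omega$ is the exterior covariant derivative.

Equations (\ref{eq:frame}) state that the contractions of $\Sigma$ and $\Delta$ with $e_0$ vanish. Since $W$ has the symmetries of a Weyl tensor, the Bianchi identities of $\omega$ read
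$$
 d_\omega\Sigma^a=\Delta^a{}_b\wedge\theta^b,\qquad d_\omega\Delta=-d_\omega W .
$$
Up to torsion terms, $d_\omega W$ is algebraically equivalent to $\nabla^{AA'}\Phi_{ABCD}$, which is $O(\nabla\varphi)$ by (\ref{eq:weyl}). Contract these identities with $e_0$ and use $\omega_0=0$ and Cartan's formula. The result is
\begin{equation}
 \partial_t\Sigma=O(\Delta),\qquad\partial_t\Delta=O(\Sigma,\nabla\varphi).
 \label{eq:sub1}
\end{equation}

Next apply $\nabla^B{}_{A'}$ to (\ref{eq:weyl}). The part of the second derivative antisymmetric in $AB$ gives a nonzero multiple of $\nabla^a\nabla_a\varphi_{CD}$. The symmetric part is a commutator. It consists of $\Sigma$ acting on $\nabla\Psi$ and of $W+\Delta$ acting on $\Psi$. The only term which contains none of $\Sigma,\Delta,\varphi$ is a multiple of $\Phi^{ABE}{}_{(C}\Phi_{D)ABE}$. This vanishes, because a contraction over three spinor indices is antisymmetric in $CD$. Hence
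\begin{equation}
 \nabla^a\nabla_a\varphi=O(\varphi,\Sigma,\Delta),\qquad\varphi|_{\cal T}=0 .
 \label{eq:sub2}
\end{equation}

Add the squared $L_2$ norms of $\varphi$, $\Sigma$ and $\Delta$ on a slice to the wave energy of $\varphi$, formed with a timelike field tangent to ${\cal T}$. The flux of $\varphi$ vanishes by the Dirichlet condition. The flux of $\Sigma$ and $\Delta$ is outward because $\partial_tF>0$. By (\ref{eq:sub1}), (\ref{eq:sub2}) and Gronwall's inequality, the sum is zero. Thus $\omega$ is the Levi-Civita connection, its curvature is $W$, and $g_{ab}$ is a vacuum metric.

\subsection{The geometry of the boundary}
\label{sec:geom}

We must show that the unknowns $N_a$, $K_{ab}$ and $\kappa$ are the unit normal, extrinsic curvature and mean curvature of the graph $X=F$. This is true at $t=0$. Let $t_0$ be the largest time up to which it is true, and suppose that $t_0<t_1$.

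Extend the frame, and hence the metric, smoothly across the boundary. No field equation is imposed on the extension. Regard $\kappa(t,y)$ and $T^a(t,y)$ as known functions. The condition that a graph $X=\tilde F$ have mean curvature $\kappa(t,y)$ is a quasilinear wave equation for $\tilde F$. It has a smooth solution for a short time after $t_0$, with the same Cauchy data as $F$. Its normal $\tilde N_a$ agrees with $N_a$ at $t_0$. So does its extrinsic curvature $\tilde K_{ab}$ with $K_{ab}$, since this is fixed by the normal along the cross-section and by the trace.

Consider (\ref{eq:cod}), (\ref{eq:N}) and (\ref{eq:F}) as a system for a graph function, a normal and an extrinsic curvature. In this system $\kappa$ is known, and the frame, connection and Riemann tensor are evaluated on the unknown graph. The timelike vector is the normalized projection of $T^a(t,y)$ orthogonal to the unknown normal.

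The triple $(F,N_a,K_{ab})$ solves this system, because the Riemann tensor equals $W$ at $X=F$. The triple $(\tilde F,\tilde N_a,\tilde K_{ab})$ solves it because the equations are identities for any timelike hypersurface. Their difference obeys a linear symmetric hyperbolic system for $(\delta N_a,\delta K_{ab})$, coupled without derivatives to $\delta F$, along with
$$
 (\partial_t+P)\delta F=\delta p_t-P^{-1}{\rm div}\,\delta p,\qquad
 \delta p=O(\delta F,\delta N).
$$
Since $P\ge0$, the $L_2$ energy estimate shows that the difference vanishes. This contradicts the choice of $t_0$.

It follows from (\ref{eq:T}) that $T^a$ satisfies the rule. By (\ref{eq:lab}), $\tau$ and $Y$ are the proper time and label of its streamlines, and $\kappa=K(\tau,Y)$. By (\ref{eq:fermi}), $\Lambda$ is Fermi transport. Consequently $\psi[W]-\Lambda\psi\Lambda^{\rm T}$ is a symmetric trace-free tensor on the current screen. For small $\epsilon$, $\Pi$ is injective on such tensors, so this tensor vanishes by (\ref{eq:bc}). This proves part (i).

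For part (iv), recall that Cauchy data satisfying the constraints determine a formal power series solution of the vacuum equations. By Borel's lemma there is a smooth metric, on an open neighborhood of ${\cal S}_0$, with these data and with Ricci tensor flat on ${\cal S}_0$. In this fixed background solve (\ref{eq:cod})--(\ref{eq:lab}) together with $\partial_tF=p_t$. After multiplication by $R^{\rm T}$ this is a quasilinear symmetric hyperbolic system on the closed surface ${\cal B}_0$, so it has a local solution. The preceding argument, with $\partial_tF=p_t$ in place of (\ref{eq:F}), shows that it describes a hypersurface with mean curvature $K(\tau,y)$. The tensor (\ref{eq:psi}) of this hypersurface is compatible by definition, and remains so when a flat term is added.

\subsection{Uniqueness and continuous dependence}

Consider two vacuum solutions in the gauge of Sec.~\ref{sec:pde}, both within $\epsilon$ of ${\bf u}_*$. For each of them $\partial_iF=p_i(U,V)$. Their difference satisfies
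\begin{align*}
 A^\mu\partial_\mu\delta U&=O(\delta U,\delta F,\partial\delta F),&
 B\,\delta U&={\cal K}\,\delta U+O(\delta V,\delta\psi),\\
 S^i\partial_i(R\,\delta V-J\,\delta U)&=O(\delta U,\delta V,\partial_\tau\delta K),&
 \partial_i\delta F&=O(\delta U,\delta V).
\end{align*}
Here ${\cal K}$ and $J$ are of size $\epsilon$, and the last three equations hold on ${\cal T}$. The differences of the data are evaluated at the coordinates $(\tau,Y)$ of one of the solutions, which form a smooth change of variables.

This linear system has the structure treated in Sec.~\ref{sec:iter}. The fields need not be flat, so (\ref{eq:e1}), (\ref{eq:e2}) and (\ref{eq:e4}) acquire initial terms. For the norm $E_s$ of the difference, the derivation of (\ref{eq:contr}) gives
$$
 E_s\le\tfrac12E_s+C\left(\|\delta\psi\|_{H^s}+\|\partial_\tau\delta K\|_{H^s}+I_s\right).
$$
This implies (\ref{eq:main}).

Suppose two spacetimes have diffeomorphic data. Identify their initial surfaces and choose the same initial frame. For small $t$ both solve the same reduced system with the same initial values. The estimate with $s=0$ shows that $U$ and $F$ coincide, so the identification of the geodesic coordinates is an isometry. Conversely, an isometry preserves the equation $G=0$. By regularity it preserves the solution $T^a$ which starts from $T_0^a$. It therefore preserves proper time, Fermi transport, $K$ and $\psi^{ab}$. This proves part (ii).

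Finally, let a sequence of compatible data converge in $C^\infty$ to the given data, and choose convergent initial frames. The Taylor series of $(U,V)$ at $t=0$ are determined recursively by (\ref{eq:F}), (\ref{eq:U}) and (\ref{eq:V}), so they converge. The map from smooth fields to Taylor series is a continuous linear surjection of Fr\'echet spaces, and hence is open. We can therefore choose the starting fields $(U^0,V^0)$ to converge in $C^\infty$. The proof of Lemma 3 then gives a common $t_1$ and uniform bounds in each $H^s$ for the tail of the sequence. Now (\ref{eq:main}) gives convergence of the solutions. This proves part (iii) and completes the proof of the {\it Covariant Boundary Data Theorem}.

\subsection{Model problem: principal null directions}

Consider the rule $G=\Psi_4$, which makes the ingoing vector $\underline\ell^a$ a principal null direction. (Aligning $\ell^a$ instead would force $\Psi_0=0$ and leave no radiation data.) Under (\ref{eq:boost}), the total variation of $G$ is $\delta\Psi_4+4\bar\beta\Psi_3$. So the rule is regular exactly when $\Psi_3\ne0$, and (\ref{eq:ck}) becomes
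\begin{equation}
 \delta\Psi_0-c\,\overline{\delta\Psi_4},\qquad c=\Psi_1/\bar\Psi_3 .
 \label{eq:pnd}
\end{equation}
Thus $\rho=|\Psi_1/\Psi_3|$, and the theorem applies if $|\Psi_1|<|\Psi_3|$ at the edge.

This threshold is sharp for the frozen coefficient problem. Take the spin-2 equations in the Minkowski half-space $x\ge0$, with constant $c$. For fields independent of $z$, (\ref{eq:pairs}) gives
$$
 (\partial_t-\partial_x)\delta\Psi_{k+1}=\partial_y\delta\Psi_k,\qquad
 (\partial_t+\partial_x)\delta\Psi_k=\partial_y\delta\Psi_{k+1}.
$$
For $\xi>0$ and $0<\mu<1$ these have the solutions
\begin{equation}
 \delta\Psi_k=a\,\mu^k
 \exp\Big\{\frac\xi2\big[(\mu^{-1}-\mu)t-(\mu^{-1}+\mu)x\big]\Big\}
 \cos\Big(\xi y+\frac{k\pi}2\Big).
\end{equation}
If $|c|>1$, take $\mu=|c|^{-1/4}$ and $a^2=c/|c|$. Then (\ref{eq:pnd}) vanishes at $x=0$. These solutions decay into the interior and grow in time at a rate proportional to $\xi$. The frozen coefficient problem is therefore ill posed. Since the modes satisfy the full Bianchi equations, the failure is not an artifact of our reduction.

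\medskip
\noindent{\bf Remark.} {\it There is also a topological restriction. If $\Psi_3\ne0$, then ${\rm Re}(\Psi_3m^a)$ is a nowhere vanishing section of the screen, which at the edge is isomorphic to the tangent bundle of ${\cal B}_0$. Hence the rule $G=\Psi_4$ can be regular only if every component of ${\cal B}_0$ is a torus. The rule $G_*$ has no such restriction.}

\section{Discussion}

When the boundary has no null principal direction, the functions $K$ and $\Psi_0$, with the Cauchy data and the edge angle, classify vacuum spacetimes up to isometry, locally in time. The hypothesis can be checked from the data at the edge. It holds for round tubes in Minkowski space and for all sufficiently small perturbations of them. Of the two geometric frames considered in~\cite{kw}, the extrinsic curvature frame therefore works for a spherical outer boundary, while a simple principal null direction cannot be used there.

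The gravitational degrees of freedom enter through a condition of Sommerfeld type. In particular, $K={\rm const}$ and $\Psi_0=0$ is a well posed condition of no incoming radiation which refers to no foliation, background metric or gauge source function. In contrast with Dirichlet data~\cite{aa1}, no derivatives are lost, and the curvature on the boundary is controlled at the same order as the data. Neither our hypothesis nor that of~\cite{aa1} implies the other.

Some hypothesis is needed for any covariant data which single out a time direction. At a hyperplane in Minkowski space, the boosts tangent to the boundary leave no timelike vector invariant. The Weyl tensor can help when $K_{ab}$ alone is degenerate. For example, on the umbilic Schwarzschild tube $r=3M$ the rule $G=C_{abcd}T^aN^bm^cN^d$ is regular, because $T^a$ belongs to a simple eigenvalue of $C_{abcd}N^bN^d$. There $\Psi_1=0$, so $\rho=0$ and the theorem applies.

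Our results concern smooth solutions for a short time. Because the data do not refer to a foliation, an evolution can be restarted from any later slice on which they remain admissible. We have not constructed a maximal development, and we do not know how long admissibility persists.

\end{document}
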